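\documentclass{article}
\usepackage{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\dd}{\,\mathrm{d}}
\newcommand{\dH}{\,\mathrm{d}\mathcal{H}^{d-1}}

\newtheorem{thm}{Theorem}[subsection]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{corr}[thm]{Corollary}
\newtheorem{defin}[thm]{Definition}
\newtheorem{assump}[thm]{Assumption}
\newtheorem{examp}[thm]{Example}

\title{Cohesive fracture as the large deviation limit\\ of gradient fields with sublinear potential}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The macroscopic shape of a lattice gradient field with superlinear potential is governed by an elastic variational principle. We determine what replaces this principle for the potential $|t|^\alpha$, $0<\alpha<1$, and for all Gaussian mixture potentials with that growth, in every dimension $d\geq2$. In a box of side $N$, profiles of height $N^{1/(2-\alpha)}$ satisfy a large deviation principle whose rate is a cohesive fracture energy. At larger heights, including the usual height $N$, only the crack energy is left and the field breaks into flat pieces. As a consequence, these models have no ergodic gradient Gibbs measure with non-zero tilt.
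\end{abstract}

\tableofcontents

\section{Introduction}

Gradient fields and free discontinuity energies both describe the deformation of a solid, one at the atomic scale and the other at the scale of the body. Introductions can be found in \cite{She} and \cite{AFP}, respectively.

A \emph{gradient field} is a random height function on a lattice in which each bond pays a potential $V$ of its height difference. A basic problem is to identify the variational principle obeyed by its macroscopic profile. For uniformly convex $V$, Funaki and Spohn \cite{FS} constructed an ergodic Gibbs measure for every tilt, and Deuschel, Giacomin and Ioffe \cite{DGI} proved a large deviation principle at volume order. Sheffield \cite{She} treated general convex potentials, and Koteck\'y and Luckhaus \cite{KL} removed convexity under a superlinear growth condition. In these results the rate is an integral of a function of the gradient.

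\emph{Cohesive fracture}, which goes back to Barenblatt \cite{Bar}, allows the profile to jump across surfaces, at a cost that depends on the opening. Energies with jumps arise as limits of lattice energies at zero temperature \cite{Cha,BG}. At positive temperature, cracks have been studied in chains of atoms \cite{JKST}. A chain with potential $|t|^\alpha$, $\alpha<1$, is a random walk with stretched exponential steps, for which Nagaev \cite{Nag} found the transition from Gaussian behaviour to one big jump. Sample path versions are given in \cite{Gan,BBRZ}.

The case left open is that of sublinear potentials in dimension $d\geq2$, where the increments are no longer independent. Fluctuation bounds are known for such potentials \cite{BrS,Sel}, but to our knowledge no variational principle is. The difficulty is that the cost of a crack is of lower order than the thermal energy. At the height where elasticity and fracture compete, the imposed strain is also far smaller than the thermal gradient of a single bond. We solve the problem for the power potentials and all Gaussian mixtures with the same growth, without a low temperature assumption.

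The rest of the introduction defines the two models and states the results. Section~\ref{sec:network} represents the field by a random network of conductances and constructs its stiffness. Section~\ref{sec:ldp} proves the large deviation principle.

\subsection{Gradient fields with sublinear potential}

Fix $d\geq2$ and $\alpha\in(0,1)$.

\begin{defin}[Admissible potential]\label{def:V}
A function $V:\R\to[0,\infty)$ is an \textbf{admissible potential} if $V(t)/|t|^\alpha\to1$ as $|t|\to\infty$ and
\[
e^{-V(t)}=\int_{(0,\infty)}e^{-wt^2/2}\,\rho(\mathrm dw)
\]
for a probability measure $\rho$ on $(0,\infty)$.
\end{defin}

By Bernstein's theorem, $|t|^\alpha$ and $(1+t^2)^{\alpha/2}-1$ are admissible. So are their positive multiples after a rescaling of $t$, so that both examples are covered at every temperature. From now on $V$ is a fixed admissible potential.

Let $\Lambda_N=\{0,\ldots,N-1\}^d$, and let $E_N$ be the set of edges $e=(x,x+e_i)$ with both endpoints in $\Lambda_N$. We write $\nabla\phi_e=\phi(x+e_i)-\phi(x)$.

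\begin{defin}[Free and pinned Gibbs measures]
For $\phi:\Lambda_N\to\R$ and boundary values $\zeta_N:\Z^d\setminus\Lambda_N\to\R$ set
\[
H_N(\phi)=\sum_{e\in E_N}V(\nabla\phi_e),\qquad
H_N^\partial(\phi)=\sum_{\substack{x\in\Lambda_N,\ y\notin\Lambda_N\\|x-y|=1}}V(\phi(x)-\zeta_N(y)).
\]
The \textbf{free measure} $\Prob_N$ has density $e^{-H_N}/Z_N$ on $\{\phi(0)=0\}$. The \textbf{pinned measure} $\Prob_N^\zeta$ has density $e^{-H_N-H_N^\partial}/Z_N^\zeta$ on $\R^{\Lambda_N}$. Here $Z_N$ and $Z_N^\zeta$ are the normalizing constants.
\end{defin}

We observe the field at height $h$ and measure its deviations at speed $s$, where
\[
h=N^\kappa,\qquad s=N^{d-1}h^\alpha,\qquad \kappa\geq\kappa_c=\frac1{2-\alpha}.
\]
For $\kappa=\kappa_c$ the cost $s$ of a crack equals the cost $N^{d-2}h^2$ of an elastic deformation.

Let $\Omega=(0,1)^d$. The \emph{profile} of $\phi$ is the function $u_N(z)=\phi(\lfloor Nz\rfloor)/h$ on $\Omega$. Each pair $(x,y)$ in $H^\partial_N$ corresponds to a face of the cell $(x+[0,1]^d)/N$ lying in $\partial\Omega$. We let $g_N:\partial\Omega\to\R$ equal $\zeta_N(y)/h$ on that face.

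\begin{assump}[Boundary values]\label{ass:g}
There is $g\in L^\infty(\partial\Omega)$ with $\int_{\partial\Omega}|g_N-g|^\alpha\dH\to0$.
\end{assump}

\subsection{Cohesive fracture energy}

The elastic constant of the limit is determined by the fluctuations of the free field.

\begin{defin}[Stiffness]\label{def:sigma}
Let
\[
r_L=L^{-d}\,\operatorname{Var}_{\Prob_L}\Big(\sum_{e\in E_L,\ e\parallel e_1}\nabla\phi_e\Big).
\]
The \textbf{stiffness} of $V$ is $\sigma=1/\lim_{L\to\infty}r_L$.
\end{defin}

The limit exists and lies in $(0,\infty)$ by Proposition~\ref{prop:sigma}.

\begin{defin}[Cohesive fracture energy]
For bounded $u\in SBV(\Omega)$ define the \textbf{crack energy}
\[
\mathcal S(u)=\int_{J_u}|[u]|^\alpha|\nu_u|_1\dH+\int_{\partial\Omega}|u-g|^\alpha\dH
\]
and the \textbf{cohesive fracture energy}
\[
\F(u)=\begin{cases}
\frac\sigma2\int_\Omega|\nabla u|^2\dd z+\mathcal S(u)&\text{if }\kappa=\kappa_c,\\
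\mathcal S(u)&\text{if }\kappa>\kappa_c\text{ and }\nabla u=0\text{ a.e.}
\end{cases}
\]
For all other bounded $u$ set $\F(u)=\infty$. For arbitrary measurable $u:\Omega\to\R$ set $\F(u)=\sup_{M\geq\|g\|_\infty}\F(u^M)$, where $u^M$ is the truncation of $u$ to $[-M,M]$.
\end{defin}

Such truncations do not increase any of the terms, so the definition is consistent. The boundary integral is the cost of a crack along $\partial\Omega$.

\subsection{Summary of results}

Let $L^0$ be the space of measurable functions $\Omega\to\R$ with the metric $\int_\Omega\min(1,|u-v|)\dd z$ of convergence in measure.

\begin{thm}[Large deviation principle]\label{thm:main}
Let $\kappa\geq\kappa_c$ and let Assumption~\ref{ass:g} hold. Then $\F$ has compact sublevel sets in $L^0$, and
\[
\lim_{N\to\infty}\frac1s\log\frac{Z_N^\zeta}{Z_N}=-\min\F.
\]
With $I=\F-\min\F$, every open $O\subset L^0$ and every closed $A\subset L^0$ satisfy
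\[
\liminf_{N}\frac1s\log\Prob_N^\zeta(u_N\in O)\geq-\inf_OI,\qquad
\limsup_{N}\frac1s\log\Prob_N^\zeta(u_N\in A)\leq-\inf_AI.
\]
\end{thm}

In particular, the profile concentrates on the minimizers of $\F$. Since $\kappa_c<1$, the classical scaling $h=N$ leads to a Plateau problem with concave cost of the multiplicity. This rules out the tilted states of the convex theory. A \emph{gradient Gibbs measure} is a law on height functions $\Z^d\to\R$ modulo constants whose conditional laws in finite sets are the pinned measures.

\begin{corr}[Absence of tilted states]\label{cor:tilt}
Every shift-invariant ergodic gradient Gibbs measure for $V$ with integrable gradients satisfies $\E\nabla\phi_e=0$ for all edges $e$.
\end{corr}

We make no claim for $\kappa<\kappa_c$ or for potentials that are not Gaussian mixtures.

The proof treats the mixing variable $w$ as a conductance, as in \cite{BK,BiS,BrS}. Its monotonicity properties are familiar from \cite{Buc,Sel}. The link to the crack energy is the Legendre relation
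\begin{equation}\label{eq:legendre}
|t|^\alpha\leq\tfrac12wt^2+\varepsilon(w),\qquad
\varepsilon(w)=\sup_{t}\big(|t|^\alpha-\tfrac12wt^2\big)=\big(1-\tfrac\alpha2\big)\big(\tfrac\alpha w\big)^{\alpha/(2-\alpha)}.
\end{equation}
Splitting a non-convex cost into a convex cost and a price for the medium is a device known from image restoration \cite{GR} and branched transport \cite{LSW}. Here $\varepsilon(w)$ bounds from below the probabilistic price of a weak edge. The argument then has three parts.
\begin{itemize}
\item We remove the thermal energy by harmonic replacement off a sparse set that contains the weak edges. What is left has exponential moments of size $e^{o(s)}$ (Lemma~\ref{lem:moment}).
\item The remaining energy is asymptotically bounded below by $\F$ (Proposition~\ref{prop:upper}).
\item For the opposite bound we cut the box into free cubes and tilt each one separately. A mismatch of height $o(h)$ between cubes costs only $o(s)$ (Proposition~\ref{prop:lower}). For this reason no uniqueness of infinite volume states is needed.
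\end{itemize}

\subsection{General notation and definitions}

\begin{itemize}
\item For $u\in BV(\Omega)$, $\nabla u$ is the approximate gradient, $J_u$ the jump set, $\nu_u$ its unit normal and $[u]$ the jump. Values on $\partial\Omega$ are traces. $SBV(\Omega)$ consists of the functions without Cantor part, and $|\nu|_1=\sum_i|\nu_i|$.
\item We use the \emph{slicing theorem} \cite[Sec.\,3.11]{AFP}. A function $u\in BV(\Omega)$ lies in $SBV(\Omega)$ if and only if, for each $i$, almost all of its restrictions $u_y$ to lines parallel to $e_i$ lie in $SBV$. Their approximate derivatives and end values are given by $(\nabla u)_i$ and the trace, and $\int\sum|[u_y]|^\alpha\dd y=\int_{J_u}|[u]|^\alpha|\nu_u\cdot e_i|\dH$.
\item For $p\in\R^d$ and an edge $e\parallel e_i$ we write $p_e=p_i$.
\item The \emph{$L$-blocks} of $\Lambda_N$ are the cubes $x_B+\Lambda_L\subset\Lambda_N$ with $x_B\in L\Z^d$, together with their internal edges. At most $C(1/L+L/N)N^d$ edges belong to no block.
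\item For $\psi:\Lambda_n\to\R$ with average $\bar\psi$ we use the seminorm
\[
\|\psi\|_n=n^{-d}\sum_{x\in\Lambda_n}|\psi(x)-\bar\psi|+n^{1-d}\sum_{x\in\partial\Lambda_n}|\psi(x)-\bar\psi|,
\]
where $\partial\Lambda_n$ is the set of sites of $\Lambda_n$ with a neighbour outside.
\item $C$ and $c$ denote positive constants independent of the size of the box. The inequality $|a+b|^\alpha\leq|a|^\alpha+|b|^\alpha$ is used without comment, as is
\begin{equation}\label{eq:V}
(1-\delta)|t|^\alpha-C_\delta\leq V(t)\leq(1+\delta)|t|^\alpha+C_\delta\qquad\text{for }\delta>0.
\end{equation}
\end{itemize}

\section{Gradient field as random network}\label{sec:network}

In this section we study the free measure through its conductances. Section~\ref{sub:law} compares them with independent ones. Section~\ref{sub:stiff} constructs $\sigma$ and bounds the probability of a small uniform tilt.

Let $G$ be a finite connected graph. Inserting Definition~\ref{def:V} on every edge extends the free measure on $G$ to a law of pairs $(\phi,\omega)$, where $\omega$ assigns a conductance $\omega_e>0$ to each edge. We keep the symbols $\Prob_N$ and $\E$ for this extension. Given $\omega$, the field $\phi$ is a standard Gaussian vector in the space of functions modulo constants with squared norm $\sum_e\omega_e(\nabla\phi_e)^2$. By the matrix-tree theorem, $\omega$ has the law
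\[
\mu_G(\mathrm d\omega)\ \propto\ T_G(\omega)^{-1/2}\prod_e\rho(\mathrm d\omega_e),\qquad
T_G(\omega)=\sum_{\text{spanning trees }\mathcal T}\ \prod_{e\in\mathcal T}\omega_e.
\]
If $G$ is a single edge, this law is $\tilde\rho(\mathrm dw)\propto w^{-1/2}\rho(\mathrm dw)$.

\subsection{Properties of the conductances}\label{sub:law}

\begin{lem}[Price of a weak edge]\label{lem:tail}
For all $q\geq0$ and $\lambda\in[0,1)$ we have $\int w^{-q}e^{\lambda\varepsilon(w)}\tilde\rho(\mathrm dw)<\infty$.
\end{lem}

\begin{proof}
Definition~\ref{def:V} gives $\rho((0,w])\leq\exp(wt^2/2-V(t))$ for every $t$. Take $t=(\alpha/w)^{1/(2-\alpha)}$, the maximizer in \eqref{eq:legendre}. Then $\rho((0,w])\leq\exp(-(1-o(1))\varepsilon(w))$ as $w\to0$. Thus $e^{\lambda'\varepsilon}$ is $\rho$-integrable for all $\lambda'<1$. The claim follows since $w^{-q-1/2}$ is a multiple of a power of $\varepsilon(w)$.
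\end{proof}

\begin{lem}[Comparison with independent pieces]\label{lem:dom}
Partition the edges of $G$ into connected subgraphs $G_1,\ldots,G_m$. Then $\omega\sim\mu_G$ and $\omega'\sim\bigotimes_k\mu_{G_k}$ can be coupled so that $\omega\geq\omega'$. Moreover, for every set $S$ of edges and every $K>0$,
\[
\mu_G(\omega_e>K\text{ for all }e\in S)\leq\rho((K,\infty))^{|S|}.
\]
\end{lem}

\begin{proof}
As a function of $\omega_e$, the polynomial $T_G$ is proportional to $\omega_e+c_e$, where $c_e\geq0$ is the effective conductance between the endpoints of $e$ in $G\setminus e$. By Rayleigh's principle, $c_e$ increases with the other conductances and with the graph. Raising $\omega_e$ from $w$ to $\hat w$ multiplies the density by $((w+c_e)/(\hat w+c_e))^{1/2}$, which is increasing in $c_e$.

Let $f$ and $f'$ be the densities of the two laws with respect to the product of the $\rho$. Raising one coordinate at a time, we obtain
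\[
\frac{f(\omega\vee\omega')}{f(\omega)}\geq\frac{f'(\omega')}{f'(\omega\wedge\omega')}\qquad\text{for all }\omega,\omega'.
\]
This is the hypothesis of the Holley--Preston theorem \cite{Pre}, whose conclusion is the monotone coupling.

The conditional law of $\omega_e$ given the other edges has a decreasing density with respect to $\rho$. It therefore gives mass at most $\rho((K,\infty))$ to $(K,\infty)$, and the second claim follows by successive conditioning.
\end{proof}

The partition into single edges shows that $\E\omega_e^{-q}$ is bounded uniformly in $G$ and $e$, for every $q\geq0$.

\subsection{Stiffness and the cost of a small tilt}\label{sub:stiff}

For a connected subgraph $B$ of $\Z^d$ and $p\in\R^d$ let
\[
R_B(p,\omega)=\max_\psi\sum_{e\in B}\big(2p_e\nabla\psi_e-\omega_e(\nabla\psi_e)^2\big).
\]
This is the dual subadditive quantity of stochastic homogenization, and the comparison of maximizers below follows \cite{AS}. It is a quadratic form in $p$, it decreases in $\omega$, and $0\leq R_B\leq\sum_{e\in B}p_e^2/\omega_e$. It equals the energy $\sum\omega_e(\nabla\psi_e)^2$ of the maximizer, and also the conditional variance of $\sum p_e\nabla\phi_e$ for the free field on $B$. The symmetries of the cube therefore give
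\begin{equation}\label{eq:mean}
\E R_{\Lambda_L}(p,\omega)=r_L|p|^2L^d\qquad\text{under }\Prob_L.
\end{equation}

\begin{prop}[Existence of the stiffness]\label{prop:sigma}
The sequence $r_L$ converges to a number $1/\sigma\in(0,\infty)$. If $\xi\in\R^d$ and $\psi_n$ is a maximizer for $R_{\Lambda_n}(\sigma\xi,\omega)$, then $\|\psi_n-\xi\cdot x\|_n/n\to0$ in probability under $\Prob_n$.
\end{prop}

\begin{proof}
\underline{Convergence:} Partition $E_n$ into $L$-blocks and single edges, and take $\omega'\leq\omega$ from Lemma~\ref{lem:dom}. Let $R'$ be the sum of $R_B(p,\omega')$ over all pieces $B$, and let $b$ be the edge function that equals the gradient of the maximizer on each piece. Let $\psi_n$ be a maximizer for $R_{\Lambda_n}(p,\omega)$. Expanding the quadratic functional on each piece around its maximizer gives
\begin{equation}\label{eq:defect}
\sum_e\omega'_e(\nabla\psi_{n,e}-b_e)^2
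=R'-\sum_e\big(2p_e\nabla\psi_{n,e}-\omega'_e(\nabla\psi_{n,e})^2\big)\leq R'-R_{\Lambda_n}(p,\omega).
\end{equation}
The expectation of the right-hand side is at most $n^d|p|^2(r_L-r_n+C/L+CL/n)$. Hence $\limsup_nr_n\leq r_L+C/L$ for every $L$, and $r_L$ has a finite limit.

\underline{Positivity:} Let $\psi(x)$ be the least number of edges with $\omega_e\leq K$ on a path in $\Lambda_L$ from $x$ to $\{x_1=0\}$. Then $\sum\omega_e(\nabla\psi_e)^2\leq dKL^d$. Suppose that $x_1=L-1$ and $\psi(x)<(L-1)/2$. Then some self-avoiding path of $L-1$ steps from $x$ has $\omega_e>K$ on at least half of its edges. By Lemma~\ref{lem:dom}, this has probability at most $(4d)^{L-1}\rho((K,\infty))^{(L-1)/2}$. Fix $K$ so large that this is at most $1/2$ for all $L\geq2$. Then
\[
\E\sum_{e\parallel e_1}\nabla\psi_e=\E\sum_{x_1=L-1}\psi(x)\geq L^d/8.
\]
Testing $R_{\Lambda_L}(e_1,\omega)$ with $\psi/(8dK)$ yields $r_L\geq1/(64dK)$.

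\underline{Shape of the maximizer:} Let $p=\sigma\xi$ and $\chi_n=\psi_n-\xi\cdot x$. By \eqref{eq:defect}, the Cauchy--Schwarz inequality and $\E(1/\omega'_e)\leq C$,
\[
\lim_{L\to\infty}\limsup_{n\to\infty}\ n^{-d}\,\E\sum_e|\nabla\psi_{n,e}-b_e|=0.
\]
For the $L$-blocks $B$, the sums $\sum_{e\in B,\,e\parallel e_i}b_e=\frac12\partial_{p_i}R_B(p,\omega')$ are independent and identically distributed, with mean $r_Lp_iL^d$ by \eqref{eq:mean}. On the single edges, $\E|b_e|\leq C$. Since $r_Lp\to\xi$, the law of large numbers implies
\begin{equation}\label{eq:weak}
n^{-d}\sum_{e=(x,x+e_i)}f(x/n)\nabla\chi_{n,e}\to0
\end{equation}
in probability for all $f\in C(\bar\Omega)$ and all $i$. Furthermore, H\"older's inequality
\begin{equation}\label{eq:holder}
\sum_e|\nabla\psi_e|^{4/3}\leq\Big(\sum_e\omega_e(\nabla\psi_e)^2\Big)^{2/3}\Big(\sum_e\omega_e^{-2}\Big)^{1/3}
\end{equation}
shows that $n^{-d}\sum|\nabla\chi_{n,e}|^{4/3}$ has bounded expectation.

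If the claim failed, we could choose realizations along a subsequence such that $\|\chi_n\|_n\geq\delta n$ for some $\delta>0$, the quantities $n^{-d}\sum|\nabla\chi_{n,e}|^{4/3}$ are bounded, and \eqref{eq:weak} holds for a countable dense set of $f$. Interpolate $\chi_n/(n-1)$ multilinearly on the grid of mesh $1/(n-1)$ in $\bar\Omega$. The gradients of the interpolants tend to zero weakly in $L^{4/3}$. The embedding of $W^{1,4/3}(\Omega)$ into $L^1(\Omega)$ and its trace map into $L^1(\partial\Omega)$ are compact. Thus, up to constants, the interpolants tend to zero in both spaces. This gives $\|\chi_n\|_n=o(n)$, a contradiction.
\end{proof}

\begin{lem}[Tilting a free cube]\label{lem:cube}
Fix $k\in\mathbb N$, $\delta>0$ and $\xi\in\R^d$, with $\xi=0$ if $\kappa>\kappa_c$. For $n=\lfloor N/k\rfloor$ we have
\[
\liminf_N\frac1s\log\Prob_n\big(\|\phi-\tfrac hN\xi\cdot x\|_n\leq\delta h\big)\geq-\frac\sigma2|\xi|^2k^{-d}.
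\]
\end{lem}

\begin{proof}
The conditional variance of $\phi(x)-\phi(y)$ is at most the sum of $1/\omega_e$ along a path from $x$ to $y$. Hence $\E\|\phi\|_n\leq C\sqrt n$. As $\kappa>1/2$, the symmetric set $U=\{\|\phi\|_n\leq\delta h/2\}$ has probability tending to one. This settles the case $\xi=0$.

Now let $\kappa=\kappa_c$, let $\psi_n$ be as in Proposition~\ref{prop:sigma}, and write $R=R_{\Lambda_n}(\sigma\xi,\omega)$. Shifting the Gaussian density and using $U=-U$ gives
\[
\Prob_n(\phi\in U+\tfrac hN\psi_n\mid\omega)\geq\exp\big(-\tfrac{h^2}{2N^2}R\big)\,\Prob_n(\phi\in U\mid\omega).
\]
For $\theta>0$, Markov's inequality shows that $R\leq(1+\theta)\E R$ with probability at least $\theta/(1+\theta)$. Also $\|\psi_n-\xi\cdot x\|_n\leq\delta N/2$ with probability tending to one. The probability in the statement is therefore at least
\[
\Big(\frac\theta{1+\theta}-o(1)\Big)\exp\Big(-(1+\theta)\frac{h^2}{2N^2}\,r_n\sigma^2|\xi|^2n^d\Big).
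\]
We conclude using $s=N^{d-2}h^2$ and letting $\theta\to0$.
\end{proof}

\section{Cohesive fracture energy as rate function}\label{sec:ldp}

We prove Theorem~\ref{thm:main} through bounds for the unnormalized measure $Q_N=(Z_N^\zeta/Z_N)\Prob_N^\zeta$. Writing $\phi=\phi^\circ+a$ with $\phi^\circ(0)=0$ and $a\in\R$, we extend it to pairs $(\phi,\omega)$ by
\[
\mathrm dQ_N=e^{-H_N^\partial(\phi^\circ+a)}\dd\Prob_N(\phi^\circ,\omega)\dd a.
\]
Keeping a single term of $H_N^\partial$ shows that
\begin{equation}\label{eq:const}
\int_\R e^{-\theta H_N^\partial(\phi^\circ+a)}\dd a\leq\int_\R e^{-\theta V(t)}\dd t<\infty\qquad\text{for }\theta>0.
\end{equation}
In particular, $Q_N\leq C\,\Prob_N$ on events that do not depend on $a$, and $Q_N$ has bounded total mass. Sections~\ref{sub:thermal} and~\ref{sub:upper} contain the upper bound, Section~\ref{sub:lower} the lower bound, and Section~\ref{sub:end} the conclusion.

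\subsection{Removal of the thermal energy}\label{sub:thermal}

Fix $\eta\in(0,1)$ with $\eta<\kappa\alpha$ and
\[
4\eta<1-\kappa\alpha\quad\text{if }\kappa=\kappa_c,\qquad\qquad\eta<\kappa(2-\alpha)-1\quad\text{if }\kappa>\kappa_c.
\]
This is possible because $\kappa_c\alpha<1$. Set $\ell=\lceil N^{1-\eta}\rceil$.

\begin{defin}[Weak edges, reduced field and reduced energy]
The set of \textbf{weak edges} is $W=\{e\in E_N\mid\omega_e<N^{-\eta}\}$. A block without weak edges is \textbf{intact}. Let $D\subset\Lambda_N$ consist of the endpoints of weak edges and of all sites with a coordinate in $\ell\Z\cup\{N-1\}$. The \textbf{reduced field} $\psi$ minimizes $\sum\omega_e(\nabla\psi_e)^2$ subject to $\psi=\phi$ on $D$. The \textbf{reduced energy} is
\[
\mathcal G_N=\frac12\sum_{e\in E_N}\omega_e(\nabla\psi_e)^2+\sum_{e\in W}\varepsilon(\omega_e)+H_N^\partial(\psi).
\]
\end{defin}

The set $D$ depends only on $\omega$ and contains $\partial\Lambda_N$, so $H_N^\partial(\psi)=H_N^\partial(\phi)$. Given $\omega$, the decomposition $\phi=\psi+(\phi-\psi)$ is orthogonal. Thus $\sum\omega_e(\nabla\psi_e)^2$ is a chi-squared variable with $|D|-1$ degrees of freedom, and $\phi-\psi$ is the centred Gaussian field with conductances $\omega$ that vanishes on $D$.

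\begin{lem}[Exponential moments of the reduced energy]\label{lem:moment}
For every $\lambda\in(0,1)$ we have $\int e^{\lambda\mathcal G_N}\dd Q_N\leq e^{o(s)}$.
\end{lem}

\begin{proof}
Integrate first over $a$, using \eqref{eq:const} with $\theta=1-\lambda$, and then over $\phi^\circ$. As $|D|\leq CN^{d-1+\eta}+2|W|$ and $N^{d-1+\eta}=o(s)$, we get
\[
\int e^{\lambda\mathcal G_N}\dd Q_N\leq C\,\E\Big[(1-\lambda)^{-|D|/2}\prod_{e\in W}e^{\lambda\varepsilon(\omega_e)}\Big]\leq e^{o(s)}\,\E\prod_{e\in E_N}f(\omega_e),
\]
where $f(w)=e^{\lambda\varepsilon(w)}/(1-\lambda)$ for $w<N^{-\eta}$ and $f(w)=1$ otherwise. Since $f$ is non-increasing, Lemma~\ref{lem:dom} bounds the last expectation by $(\int f\dd\tilde\rho)^{|E_N|}$. Lemma~\ref{lem:tail} with $q=d/\eta$ gives $\int f\dd\tilde\rho\leq1+CN^{-d}$, so this power is bounded.
\end{proof}

Call a sequence of events \emph{negligible} if $\frac1s\log Q_N$ of these events tends to $-\infty$.

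\begin{lem}[Negligible events]\label{lem:negl}
Let $\delta>0$. The failure of
\begin{equation}\label{eq:G1}
N^{-d}\sum_x|\phi(x)-\psi(x)|^2\leq\delta h^2
\end{equation}
is negligible. If $\kappa=\kappa_c$, there is a constant $C_0$ such that for every $L$ and $p\in C(\bar\Omega;\R^d)$ the same is true for
\begin{equation}\label{eq:G2}
\sum_{e\notin W}\omega_e^{-2}\leq C_0N^d,\qquad
N^{-d}\sum_{\text{intact $L$-blocks }B}R_B\big(p(x_B/N),\omega\big)\leq r_L\int_\Omega|p|^2\dd z+\delta.
\end{equation}
\end{lem}

\begin{proof}
These events do not depend on $a$, so we may use $\Prob_N$. Let $\Sigma$ be the conditional covariance matrix of $\chi=\phi-\psi$. Every site is joined to $D$ by a straight path in direction $-e_1$ consisting of at most $\ell$ edges, none of them weak. This gives $\Sigma_{xx}\leq\ell N^\eta\leq2N$. It also gives the Poincar\'e inequality $\sum f(x)^2\leq\beta\sum\omega_e(\nabla f_e)^2$ for all $f$ vanishing on $D$, with $\beta=\ell^2N^\eta\leq4N^{2-\eta}$. Hence the eigenvalues of $\Sigma$ are at most $\beta$, and
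\[
\E\Big[\exp\Big(\frac1{4\beta}\sum_x\chi(x)^2\Big)\Bigm|\omega\Big]=\det\Big(1-\frac\Sigma{2\beta}\Big)^{-1/2}\leq\exp\Big(\frac{\operatorname{tr}\Sigma}{2\beta}\Big)\leq\exp\Big(\frac{N^{d+1}}\beta\Big).
\]
Since $h^2/N\to\infty$, for large $N$ the estimate \eqref{eq:G1} fails with probability at most $\exp(-ch^2N^{d-2+\eta})\leq\exp(-cN^\eta s)$.

Both sums in \eqref{eq:G2} increase if we replace $\omega$ by $\omega\vee N^{-\eta}$ and then sum over all edges or all blocks. They increase again if $\omega$ is replaced by the field $\omega'$ of Lemma~\ref{lem:dom}, for the partition into single edges in the first case and into blocks and single edges in the second. The summands are now independent and lie in $[0,CN^{2\eta}]$. Their means are at most $\int w^{-2}\dd\tilde\rho$ and $r_L|p(x_B/N)|^2L^d$, respectively. With $C_0=1+d\int w^{-2}\dd\tilde\rho$, Hoeffding's inequality bounds both failure probabilities by $\exp(-cN^{d-4\eta})$ for large $N$. Finally, $N^{d-4\eta}/s\to\infty$ by the choice of $\eta$.
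\end{proof}

\subsection{Upper bound}\label{sub:upper}

We use the following case of Ambrosio's closure theorem \cite[Thm.\,4.7]{AFP}. Let $w_N$ be uniformly bounded $SBV$ functions on a bounded interval, with $w_N\to w$ in $L^1$ and $\int|w_N'|^{4/3}+\sum|[w_N]|^\alpha$ bounded. Then $w\in SBV$, $w_N'\rightharpoonup w'$ weakly in $L^1$, and $\sum|[w]|^\alpha\leq\liminf_N\sum|[w_N]|^\alpha$.

\begin{prop}[Likely sets contain profiles of low energy]\label{prop:upper}
Let $t\in[0,\infty)$, and let $A_N\subset L^0$ be Borel sets with $Q_N(u_N\in A_N)\geq e^{-(t+o(1))s}$ along a subsequence. Then there are elements of $A_N$ that converge along a further subsequence to some $u\in L^0$ with $\F(u)\leq t$.
\end{prop}

\begin{proof}
\underline{Choice of configurations:} Let $\delta>0$ and choose $\lambda<1$ with $\lambda(t+\delta)>t$. By Lemma~\ref{lem:moment}, $Q_N(\mathcal G_N>(t+\delta)s)=o(Q_N(u_N\in A_N))$. The same holds for any finite union of negligible events. A diagonal argument thus provides pairs $(\phi,\omega)$ with $u_N\in A_N$ and $\mathcal G_N\leq(t+o(1))s$ such that each estimate of Lemma~\ref{lem:negl} holds eventually. Here $\delta>0$ and $L$ are arbitrary, and $p$ ranges over a countable dense set $\mathcal P\subset C(\bar\Omega;\R^d)$.

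Let $v_N$ be the profile of $\psi$. By \eqref{eq:G1}, $u_N-v_N\to0$ in $L^2$. Define $a_N:\Omega\to\R^d$ as follows: on the cell of $x$, its $i$-th component is $N\nabla\psi_e/h$ if $e=(x,x+e_i)\in E_N\setminus W$, and zero otherwise. Set
\[
K_N=\frac1{2s}\sum_{e\notin W}\omega_e(\nabla\psi_e)^2,\qquad
S_N=\frac1s\sum_{e\in W}|\nabla\psi_e|^\alpha+\int_{\partial\Omega}|v_N-g|^\alpha\dH.
\]
We apply \eqref{eq:legendre} on the weak edges, and \eqref{eq:V} and Assumption~\ref{ass:g} to the $o(s)$ boundary terms. This yields
\begin{equation}\label{eq:budget}
\limsup_N\,(K_N+S_N)\leq t.
\end{equation}
If $\kappa=\kappa_c$, then $a_N$ is bounded in $L^{4/3}$ by \eqref{eq:G2} and by \eqref{eq:holder} applied on $E_N\setminus W$. If $\kappa>\kappa_c$, then $\int|a_N|^2\leq2N^{1+\eta}h^{\alpha-2}K_N\to0$.

\underline{Compactness:} Summing increments from the boundary along lines in direction $e_1$ gives
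\[
\int_\Omega|v_N|^\alpha\dd z\leq\|g\|_\infty^\alpha+S_N+\|a_N\|_{L^1}^\alpha\leq C.
\]
The total variation of the truncation $v_N^M$ is at most $C\|a_N\|_{L^1}+(2M)^{1-\alpha}S_N$. By compactness in $BV$ and a diagonal argument, a subsequence of $v_N$ converges in measure to a function $u$ that is finite almost everywhere.

It remains to prove $\F(u^M)\leq t$ for $M\geq\|g\|_\infty$. Truncating $\psi$ at $\pm Mh$ increases none of $K_N$, $S_N$ and $|a_N|$, and its minimality is no longer needed. We may therefore assume that $|v_N|\leq M$, $v_N\to u$ in $L^1$ and $u\in BV(\Omega)$.

\underline{Crack energy:} Fix a direction $e_i$ and a line parallel to it, labelled by $y\in(0,1)^{d-1}$. On each interval $[j/N,(j+1)/N)$ of this line, let $w_{N,y}$ be the affine function that starts at the value of $v_N$ and has slope $(a_N)_i$. Extend it to $(-1,2)$ by the values of $g$ at the two ends of the line, and extend the slice $u_y$ in the same way. Then $|w_{N,y}|\leq M$. Its jumps come from the weak edges and the two ends, so summing $\int\sum|[w_{N,y}]|^\alpha\dd y$ over the $d$ directions gives $S_N$. Since $|w_{N,y}-v_N|\leq|a_N|/N$ on $(0,1)$, we may assume that $w_{N,y}\to u_y$ in $L^1$ for almost every $y$.

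For $p\in\mathcal P$ and $\theta>0$ consider
\[
\Phi_N(y)=\int_0^1\big(p_iw_{N,y}'+\theta|w_{N,y}'|^{4/3}\big)+\sum|[w_{N,y}]|^\alpha.
\]
These functions are uniformly bounded below and have bounded integrals. By Fatou's lemma, $\liminf_N\Phi_N(y)<\infty$ for almost every $y$. For such $y$, the closure theorem applies to a subsequence attaining the lower limit. It shows that $u_y\in SBV$ and
\[
\liminf_N\Phi_N(y)\geq\int_0^1p_iu_y'+\sum|[u_y]|^\alpha.
\]
Hence $u\in SBV(\Omega)$. Integrating in $y$, summing over $i$ and letting $\theta\to0$, we arrive at
\begin{equation}\label{eq:slice}
\liminf_N\Big(\int_\Omega p\cdot a_N\dd z+S_N\Big)\geq\int_\Omega p\cdot\nabla u\dd z+\mathcal S(u).
\end{equation}
If $\kappa>\kappa_c$, the left-hand side is at most $t$ for every $p\in\mathcal P$. Then $\nabla u=0$ and $\mathcal S(u)\leq t$, as claimed.

\underline{Elastic energy:} Let $\kappa=\kappa_c$ and $\tau=h/N$, so that $s=\tau^2N^d$. On an intact $L$-block $B$, with $\bar p=p(x_B/N)$, the definition of $R_B$ gives
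\[
\sum_{e\in B}\omega_e(\nabla\psi_e)^2\geq2\tau\sum_{e\in B}\bar p_e\nabla\psi_e-\tau^2R_B(\bar p,\omega).
\]
On each remaining edge $e=(x,x+e_i)\notin W$ we use $\omega_e(\nabla\psi_e)^2\geq2\tau p_i\nabla\psi_e-\tau^2p_i^2/\omega_e$, with $p$ evaluated at $x/N$. Since $|W|\varepsilon(N^{-\eta})\leq\mathcal G_N=o(N^d)$, there are at most $(C/L+o(1))N^d$ such edges. By \eqref{eq:G2} and the Cauchy--Schwarz inequality, the sum of $1/\omega_e$ over them is at most $(CL^{-1/2}+o(1))N^d$. Adding up, and using \eqref{eq:G2} and the uniform continuity of $p$, we find
\[
K_N\geq\int_\Omega p\cdot a_N\dd z-\frac{r_L}2\int_\Omega|p|^2\dd z-C\|p\|_\infty^2L^{-1/2}-o(1)
\]
with $C$ independent of $L$. Combine this with \eqref{eq:budget} and \eqref{eq:slice}, and let $L\to\infty$. Then
\[
t\geq\int_\Omega\Big(p\cdot\nabla u-\frac{|p|^2}{2\sigma}\Big)\dd z+\mathcal S(u).
\]
The supremum of the right-hand side over $p\in\mathcal P$ is $\F(u)$.
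\end{proof}

\subsection{Lower bound}\label{sub:lower}

We need a special case of the approximation theorem of Conti, Focardi and Iurlano.

\begin{prop}[\cite{CFI}]\label{prop:CFI}
Let $u\in SBV(\Omega)$ with $\nabla u\in L^2$ and $\int_{J_u}|[u]|^\alpha\dH<\infty$. There are functions $u_j$, each affine on the simplices of a locally finite decomposition of $\R^d$, such that $u_j\to u$ strictly in $BV(\Omega)$, $\nabla u_j\to\nabla u$ in $L^2(\Omega)$, and
\[
\int_{J_{u_j}\cap\Omega}|[u_j]|^\alpha|\nu_{u_j}|_1\dH\to\int_{J_u}|[u]|^\alpha|\nu_u|_1\dH.
\]
\end{prop}

Call $u$ \emph{cubical} if for some $k$ it is affine on each cube $(m+(0,1)^d)/k$, $m\in\Lambda_k$. If $\kappa>\kappa_c$, we require it to be constant on these cubes.

\begin{lem}[Density of cubical functions]\label{lem:dense}
Every $u\in L^0$ with $\F(u)<\infty$ is a limit of cubical functions $u_j$ with $\limsup_j\F(u_j)\leq\F(u)$.
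\end{lem}

\begin{proof}
By truncation we may assume that $u$ is bounded. If $\kappa=\kappa_c$, we may further assume that $u$ is piecewise affine as in Proposition~\ref{prop:CFI}, since strict convergence implies convergence of the traces in $L^1$. If $\kappa>\kappa_c$, then $\nabla u=0$.

Choose $X$ uniformly in $(0,1)^d$ and put $z_m=(m+X)/k$. On the cube with index $m$ define $\hat u_k(z)=u(z_m)+\nabla u(z_m)\cdot(z-z_m)$. As $k\to\infty$, the expected distance between $\hat u_k$ and $u$ tends to zero in $L^1(\Omega)$ and, by the trace theorem, in $L^1(\partial\Omega)$. Also $\E\int|\nabla\hat u_k|^2=\int|\nabla u|^2$.

Consider the face between the cubes $m$ and $m+e_i$. If $\nabla u=0$, the jump of $\hat u_k$ on this face is almost surely the sum of the jumps of $u$ along $[z_m,z_{m+e_i}]$. In the piecewise affine case the same holds with an error $O(1/k)$. This error vanishes unless the segment meets the boundary of a simplex, which happens for $O(k^{d-1})$ segments. Each face has area $k^{1-d}$, so the slicing theorem gives
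\[
\E\int_{J_{\hat u_k}}|[\hat u_k]|^\alpha\dH\leq\sum_{i=1}^d\int_{J_u}|[u]|^\alpha|\nu_u\cdot e_i|\dH+Ck^{-\alpha}.
\]
Thus $\limsup_k\E\F(\hat u_k)\leq\F(u)$, and Markov's inequality provides suitable realizations.
\end{proof}

\begin{prop}[Probability of a neighbourhood]\label{prop:lower}
If $O\subset L^0$ is open and $u\in O$, then $\liminf_N\frac1s\log Q_N(u_N\in O)\geq-\F(u)$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:dense} we may assume that $u$ is cubical, with affine pieces $f_m$ of slopes $\xi_m$, $m\in\Lambda_k$. Constants may now depend on $u$ and $k$. Let $n=\lfloor N/k\rfloor$. Divide $\Lambda_N$ into the cubes $nm+\Lambda_n$ and $O(N^{d-1})$ single sites, and call all of these \emph{parts}. Let $\Gamma$ be the set of edges between different parts, so that $|\Gamma|=O(N^{d-1})$.

In $Z_N$, drop all edges of $\Gamma$ except for a spanning tree of the parts. Since $V\geq0$, this increases the integral, which then factorizes. Hence
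\begin{equation}\label{eq:Z}
Z_N\leq Z_n^{k^d}e^{CN^{d-1}}.
\end{equation}

For $x\in\Lambda_N$ set $m(x)_i=\min(\lfloor x_i/n\rfloor,k-1)$ and $\phi^*(x)=hf_{m(x)}(x/N)$. Let $\mathcal A$ be the set of fields $\phi$ such that the average of $\phi-\phi^*$ over every part lies in $[-\frac12,\frac12]$, and $\|\phi-\phi^*\|_n\leq\delta h$ on every cube. For small $\delta$ and large $N$, the profile of each $\phi\in\mathcal A$ lies in $O$.

By convergence of Riemann sums and Assumption~\ref{ass:g},
\[
\sum_{e\in\Gamma}|\nabla\phi^*_e|^\alpha+\sum_{\substack{x\in\Lambda_N,\ y\notin\Lambda_N\\|x-y|=1}}|\phi^*(x)-\zeta_N(y)|^\alpha=(\mathcal S(u)+o(1))s.
\]
Here each edge of $\Gamma$ on which $m(x)$ is constant contributes only $O((h/N)^\alpha)$. The sites of $\Lambda_N$ occurring in these sums are single sites or boundary sites of cubes. There are $O(N^{d-1})$ of them, and for $\phi\in\mathcal A$ H\"older's inequality bounds the sum of $|\phi-\phi^*|^\alpha$ over them by $(C\delta^\alpha+o(1))s$. With \eqref{eq:V} we obtain, uniformly on $\mathcal A$,
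\[
\sum_{e\in\Gamma}V(\nabla\phi_e)+H_N^\partial(\phi)\leq(1+\delta)\big(\mathcal S(u)+C\delta^\alpha+o(1)\big)s.
\]
The integral over $\mathcal A$ of the Boltzmann weight of all other edges factorizes over the parts. Each average ranges over an interval of length one, so this integral equals
\[
\prod_{m\in\Lambda_k}Z_n\,\Prob_n\big(\|\phi-\tfrac hN\xi_m\cdot x\|_n\leq\delta h\big).
\]
Now \eqref{eq:Z} and Lemma~\ref{lem:cube} give
\[
\liminf_N\frac1s\log Q_N(\mathcal A)\geq-\frac\sigma2\int_\Omega|\nabla u|^2\dd z-(1+\delta)(\mathcal S(u)+C\delta^\alpha),
\]
and we let $\delta\to0$.
\end{proof}

\subsection{Large deviation principle and its consequences}\label{sub:end}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
\underline{Compact sublevel sets:} Let $\F(f_j)\leq t$ for all $j$. By Proposition~\ref{prop:lower} there are $N_1<N_2<\ldots$ such that the profile lies within distance $1/j$ of $f_j$ with $Q_{N_j}$-measure at least $e^{-(t+1/j)s}$. Proposition~\ref{prop:upper}, applied to these balls, shows that a subsequence of $f_j$ converges to some $u$ with $\F(u)\leq t$. Since $\F(0)<\infty$, the minimum of $\F$ is finite and attained.

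\underline{Large deviation bounds:} Let $A$ be closed and $\limsup_N\frac1s\log Q_N(u_N\in A)=-t>-\infty$. Then $t\geq0$, because $Q_N$ has bounded mass. Proposition~\ref{prop:upper} with $A_N=A$ gives $\inf_A\F\leq t$. This is the upper bound for $Q_N$ with rate $\F$, and Proposition~\ref{prop:lower} is the lower bound. Applied to the whole space, they show that $\frac1s\log(Z_N^\zeta/Z_N)\to-\min\F$. Dividing $Q_N$ by its total mass completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tilt}]
Let $\xi_i=\E(\phi(e_i)-\phi(0))$ and suppose that $\xi\neq0$. By the ergodic theorem, $(\phi(ne_i)-\phi(0))/n$ converges in $L^1$. A shift by $e_j$ changes the numerator by a difference of two gradient variables. The limit is therefore invariant under all shifts and equals $\xi_i$. Normalize $\phi(-e_1)=0$ and follow the coordinate directions one after another. This gives $\E|\phi(x)-\xi\cdot x|=o(N)$, uniformly for $|x|_\infty\leq N$.

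Take $\kappa=1$ and $g(z)=\xi\cdot z$. Then $u_N\to g$ in probability, and along a subsequence the random boundary values satisfy Assumption~\ref{ass:g} almost surely. However, $\F(g)=\infty$, so $\inf_AI>0$ for a small closed ball $A$ around $g$. By Theorem~\ref{thm:main}, the conditional probability of $u_N\in A$ given the field outside $\Lambda_N$ tends to zero almost surely along that subsequence. Taking expectations contradicts $u_N\to g$.
\end{proof}

We end with an example showing that both terms of $\F$ matter at the critical height.

\begin{examp}[Transition from elasticity to fracture]
Let $\kappa=\kappa_c$ and $g(z)=\lambda z_1$ with $\lambda>0$. Suppose that the jumps of $u$ along a line in direction $e_1$, including those at the boundary, sum to $j$. Then this line contributes at least $\frac\sigma2(\lambda-j)^2+|j|^\alpha$ to $\F(u)$. For $j\neq0$ this exceeds $\frac\sigma2\lambda^2=\F(g)$ whenever
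\[
\lambda<\min_{t>0}\Big(\frac t2+\frac{t^{\alpha-1}}\sigma\Big).
\]
For such $\lambda$ the affine function $g$ is the only minimizer, and $u_N\to g$ in probability. On the other hand, $\F(0)\leq2d\lambda^\alpha$, whereas every profile without interior or boundary cracks costs at least $\frac\sigma2\lambda^2$. For $\lambda^{2-\alpha}>4d/\sigma$ the field therefore concentrates on cracked profiles.
\end{examp}

\end{document}
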